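\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{TheoremNoNumber}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mi}{M^{\mathrm{int}}}
\newcommand{\Jet}{\mathcal{J}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{The Poisson embedding approach without real analyticity}
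\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the local source-to-solution map of a $C^\infty$ quasilinear or fully nonlinear elliptic equation on a compact manifold of dimension $n\geq2$ determines the manifold, and determines the equation near the zero solution up to a contact transformation. For quasilinear equations with $n\geq3$ the transformation is a change of the variables $(x,u)$. On closed manifolds the condition is also sufficient. This removes real analyticity from a theorem of Lassas, Liimatainen and Salo. The main step is to solve the smooth anisotropic Calder\'on problem, with interior or partial boundary data, for arbitrary real scalar elliptic operators of second order.
\end{abstract}

\maketitle

\section{Introduction}

The anisotropic Calder\'on problem asks whether a compact Riemannian manifold is determined by the Cauchy data of its harmonic functions. More generally, one may ask how much of an elliptic equation on an unknown manifold can be read from measurements in a small open set. In dimensions $n\geq3$ the classical answers \cite{LeU,LaU} require real analyticity. Lassas, Liimatainen and Salo \cite{LLS} approached the question through the \emph{Poisson embedding}, which labels a point by the values of all solutions there. They proved the following result.

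\begin{TheoremNoNumber}[{\cite[Theorem 1.1]{LLS}}]
Let
\begin{equation}\label{quasi}
Q(u)=\mathcal A^{kl}(x,u,du)\nabla_k\nabla_lu+\mathcal B(x,u,du)
\end{equation}
be uniformly elliptic on a compact connected Riemannian manifold $(M,g)$ with boundary, with $Q(0)=0$ and with invertible Dirichlet linearization at $0$. Within the class of real analytic $M$, $g$, $\mathcal A$, $\mathcal B$, the source-to-solution map for small sources in an open set determines $\Mi$ and the operator $Q$ up to a diffeomorphism.
\end{TheoremNoNumber}

In this paper we solve the same problem for $C^\infty$ coefficients, and for fully nonlinear equations.

For the Laplace--Beltrami operator and $n\geq3$, smooth uniqueness from one boundary patch was recently obtained by OpenAI \cite{OA1}. See \cite{CO} for a formal verification and \cite{OA2} for unitary connections of rank two. These results do not cover general potentials or drift terms, which appear when \eqref{quasi} is linearized. A metric and a potential are recovered together in \cite{CLLT} in the real analytic case, and in \cite{CLT} on smooth surfaces with full data. On smooth manifolds with $n\geq3$, potentials and nonlinear terms have been recovered on special backgrounds, such as conformally transversally anisotropic ones \cite{DKSU,FO,LLLS}.

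\subsection{An inverse problem for nonlinear equations}
The manifolds $M$, $M_1$, $M_2$ are always compact, connected and $C^\infty$, of dimension $n\geq2$, with smooth and possibly empty boundary. Let $\Jet^kM$ be the bundle of $k$-jets of real functions. We consider operators
\[
Q(u)=F(j^2u),
\]
where $F$ is a smooth real function near the zero section of $\Jet^2M$. We call $Q$ \emph{admissible} if $Q(0)=0$, the linearization $L$ at $0$ has positive definite principal matrix, and the Dirichlet problem for $L$ is uniquely solvable. Fix $0<\alpha<1$ and a nonempty open set $W\subset\Mi$. By the implicit function theorem, for $f\in C_c^\infty(W)$ small in $C^\alpha$ the problem
\[
Q(u)=f\text{ in }M,\qquad u|_{\p M}=0
\]
has a unique solution $u_f$ that is small in $C^{2,\alpha}$. The source-to-solution map is $S(f)=u_f|_W$.

When comparing two manifolds we identify their measurement sets by a given diffeomorphism. We say that $S_1=S_2$ \emph{near zero} if, for each compact subset of $W$, the maps agree on all sufficiently small sources supported there.

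The conclusion of \cite{LLS} is false for smooth coefficients. For example, $\Delta_gu$ and $\Delta_g(u+\chi u^2)$ give the same data if $\chi$ vanishes on $W$. To describe the full gauge, let $\theta=du-p\,dx$ be the contact form on $\Jet^1M$. A \emph{contact transformation} is a diffeomorphism $\Phi$ between open sets of $1$-jets that preserves $\theta$ up to a factor. A $2$-jet is a tangent plane to the graph of some $j^1u$, so $\Phi$ induces a map $\Phi^{(2)}$ of $2$-jets wherever the image plane is transversal to the fibers. The contact transformations induced by diffeomorphisms $(x,u)\mapsto(X(x,u),U(x,u))$ are called \emph{point transformations}.

\begin{Theorem}\label{thm_main}
Let $Q_j(u)=F_j(j^2u)$ be admissible operators on $M_j$, $j=1,2$, with a common measurement set $W$.
\begin{enumerate}
\item[(a)] Suppose that $S_1=S_2$ near zero. Then there are a diffeomorphism $J:M_1\to M_2$, a contact transformation $\Phi$ between neighborhoods of the zero sections of $\Jet^1\Mi_1$ and $\Jet^1\Mi_2$ with $\Phi(0_x)=0_{J(x)}$, and a smooth nowhere vanishing function $c$ such that
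\begin{equation}\label{contact}
F_1=c\,(F_2\circ\Phi^{(2)})
\end{equation}
near the zero section of $\Jet^2\Mi_1$. Over $W$ one has $\Phi=\Id$, and $c=1$ near the zero section.
\item[(b)] If in addition $n\geq3$ and both operators have the form \eqref{quasi}, then $\Phi$ is a point transformation near the zero section.
\item[(c)] Conversely, suppose that $\Phi$ and $c$ as in (a) exist near the zero sections over all of $M_1$, and that $\Phi$ preserves the condition $x\in\p M$, $u=0$. Then $S_1=S_2$ near zero.
\end{enumerate}
\end{Theorem}

On closed manifolds the theorem thus gives a necessary and sufficient condition. If there is a boundary, (a) and (c) are not exact converses, since $\Phi$ is constructed over the interior, as is the diffeomorphism in \cite{LLS}. Some restriction is unavoidable, because the jets of Dirichlet solutions do not fill a neighborhood of the zero section at the boundary. Theorem \ref{thm_nlbdry} is a version with partial boundary data.

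\subsection{Linear equations}
Theorem \ref{thm_main} rests on the following classification, which is exact also when there is a boundary. No symmetry or sign condition is imposed on the lower order terms.

\begin{Theorem}\label{thm_lin}
Two admissible linear operators $L_j$ on $M_j$ have the same source-to-solution map on $W$ if and only if there are a diffeomorphism $J:M_1\to M_2$ and positive functions $b,c\in C^\infty(M_1)$ such that
\begin{equation}\label{gauge}
L_1(b\,J^*u)=c\,J^*(L_2u),\qquad u\in C^\infty(M_2),
\end{equation}
and $J=\Id$, $b=c=1$ on $W$.
\end{Theorem}

Now let $\Gamma$ be a common nonempty open subset of $\p M_1$ and $\p M_2$, and let $\nu_j$ be a smooth outward transversal vector field along $\Gamma$. For $f\in C_c^\infty(\Gamma)$ put $\Lambda_jf=\nu_ju|_\Gamma$, where $L_ju=0$ and $u|_{\p M_j}=f$.

\begin{Theorem}\label{thm_bdry}
For admissible linear operators, $\Lambda_1=\Lambda_2$ if and only if \eqref{gauge} holds with a diffeomorphism $J:M_1\to M_2$ and positive $b,c\in C^\infty(M_1)$ satisfying $J=\Id$, $J_*\nu_1=\nu_2$, $b=1$ and $\nu_1b=0$ on $\Gamma$.
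\end{Theorem}

\begin{Corollary}\label{cor_pot}
Let $n\geq3$, let $L_j=\Delta_{g_j}+q_j$ be admissible, where $\Delta_g=\operatorname{div}_g\nabla_g$, and let $\nu_j$ be the unit normals. If $\Lambda_1=\Lambda_2$, then
\[
J^*g_2=b^{\frac4{n-2}}g_1,\qquad J^*q_2=b^{-\frac{n+2}{n-2}}(\Delta_{g_1}+q_1)b
\]
with $J$ and $b$ as in Theorem \ref{thm_bdry}. If $(M_1,g_1)=(M_2,g_2)$, then $q_1=q_2$.
\end{Corollary}

The first assertion removes analyticity from \cite[Theorem 1.1]{CLLT}. The second solves, for smooth potentials, the local data problem stated as open in \cite{BLU}. By \cite{DEHKN}, diffeomorphisms alone do not account for the nonuniqueness even when $q_1=q_2$ is a nonzero constant.

\subsection{Remarks on the method}
We use the Poisson embedding of \cite{LLS} up to scalar factors, with quotients of solutions as coordinates, as in \cite{CLLT,LLS2}. Analytic continuation is replaced by a local theorem whose framework is that of \cite{OA1}. In that work the two Green functions are combined into a mixed kernel, which is continued towards the diagonal after a dilation. Its flux transfers solutions of one equation to solutions of the other and reproduces affine functions. The continuation uses doubly orthogonal expansions, as for separately harmonic functions \cite{Ze}. We prove the versions of these steps that we need, and use no result of \cite{OA1}.

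The central estimate in \cite{OA1} is a uniform bound on shrinking spheres, obtained with spherical harmonics. We replace it by two new ingredients. The first is an energy estimate for the ultrahyperbolic operator $\Delta_x-\Delta_y$ in a negatively curved conformal metric. Negative curvature plays a role similar to the one it has in tensor tomography \cite{PS}. The estimate tolerates arbitrary lower order terms, but it loses a power of the radius. The second ingredient, based on the conformal Killing equation, shows that the transfer operator is close enough to the identity to recover this loss.

For nonlinear equations we linearize at every small solution, in the spirit of \cite{Is,SU}. Theorem \ref{thm_lin} gives one diffeomorphism for each source, and we show that these fit together into a single contact transformation.

\subsection{Outline of the paper}
Section \ref{sec_poisson} discusses the Poisson embedding, and Section \ref{sec_product} the continuation of solutions on product domains. The local theorem is proved in Section \ref{sec_local}. Section \ref{sec_linear} treats linear equations and Section \ref{sec_nonlinear} nonlinear ones. Appendix \ref{sec_runge} contains the required Runge approximation result.

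\section{Poisson embedding}\label{sec_poisson}

By an elliptic operator we mean a second order operator with smooth real coefficients and principal part $g^{kl}\p_k\p_l$, where $g$ is a Riemannian metric, called the metric of the operator. Adjoints refer to a fixed smooth density, which in $\R^n$ is Lebesgue measure. We freely use interior estimates and unique continuation from open sets.

Let $L$ be admissible and linear, let $G$ be its Dirichlet inverse, and write $u_f=Gf$. The next result is proved in Appendix \ref{sec_runge}.

\begin{Proposition}\label{prop_runge}
Let $Z\subset M$ be finite. At each interior point of $Z$ prescribe a $2$-jet satisfying $Lu=0$, and at each boundary point of $Z$ a finite jet of $\p_\nu u|_{\p M}$. Then some $u_f$ with $f\in C_c^\infty(W\setminus Z)$ has all these jets.
\end{Proposition}

Let $\varrho$ be a boundary defining function, with $\varrho=1$ if $\p M=\emptyset$. We define the Poisson embedding on all of $M$ by
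\[
R(x)f=(u_f/\varrho)(x),\qquad f\in C_c^\infty(W).
\]
By Proposition \ref{prop_runge},
\begin{equation}\label{separate}
R(x)\text{ and }R(y)\text{ are linearly independent whenever }x\neq y.
\end{equation}
This remains true when $W$ is replaced by any nonempty open subset.

\begin{Lemma}[Quotient coordinates]\label{lem_coords}
Let $x_0\in M$. Consider sources $f_0,\dots,f_n$ vanishing near $x_0$ with $R(x_0)f_0\neq0$, and put $v_k=u_{f_k}/u_{f_0}$ and $v'=(v_1,\dots,v_{n-1})$.
\begin{enumerate}
\item[(a)] If $x_0\in\Mi$, the sources can be chosen so that $(v_1,\dots,v_n)$ is a chart near $x_0$.
\item[(b)] If $x_0\in\p M$, then $g(d\varrho,dv_k)=0$ on $\p M$ near $x_0$. The sources can be chosen so that $(v',\varrho)$ is a chart in which $\p_\varrho v_n|_{\p M}=0$ and $\p_\varrho^2v_n(x_0)\neq0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Part (a) follows from Proposition \ref{prop_runge}. In (b) the $v_k$ are smooth up to the boundary. Together with the constants they are annihilated by
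\[
\hat Lv=u_{f_0}^{-1}L(u_{f_0}v)=Lv-(L1)v+2g(du_{f_0},dv)/u_{f_0}.
\]
This gives the first claim. Choose the sources so that, on $\p M$, $v'$ is a chart centered at $x_0$ and $v_n=|v'|^2+O(|v'|^3)$. In the chart $(v',\varrho)$ we have $g^{kn}|_{\p M}=0$ for $k<n$, and $\hat L=g^{kl}\p_k\p_l+(2g^{nn}/\varrho+O(1))\p_\varrho$. Hence $\p_\varrho v_n|_{\p M}=0$, and $3g^{nn}\p_\varrho^2v_n=-2\sum_{k<n}g^{kk}\neq0$ at $x_0$.
\end{proof}

These conditions on the sources say that certain polynomials in finitely many jets do not vanish. Given points $x_j\in M_j$, we can therefore satisfy them on both manifolds with the same sources, by taking a generic point on the line joining two good choices.

\subsection{Comparison of two embeddings}
Suppose that $L_1$ and $L_2$ have the same source-to-solution map, and fix a ball $W_0\Subset W$. Let $\mU'$ be the set of points of $\Mi_1$ near which there are a local diffeomorphism $J$ into $\Mi_2$ and a smooth nonvanishing function $b$ with
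\begin{equation}\label{match}
u_f^1=b\,J^*u_f^2,\qquad f\in C_c^\infty(W_0).
\end{equation}
By \eqref{separate}, $J$ and $b$ are well defined on $\mU'$ and $J$ is injective. Moreover $W\subset\mU'$, with $J=\Id$ and $b=1$ there. Let $\mU$ be the component of $\mU'$ containing $W_0$.

\begin{Lemma}\label{lem_green}
Identity \eqref{gauge} holds on $\mU'$ with a smooth nonvanishing $c$ that equals $1$ on $W$. Moreover, $G_1(cJ^*f)=bJ^*G_2f$ in $\mU$ for all $f\in C_c^\infty(J(\mU))$.
\end{Lemma}
\begin{proof}
By \eqref{match} and Proposition \ref{prop_runge}, the nonzero functional $u\mapsto L_1(bJ^*u)(x)$ vanishes on the $2$-jets with $L_2u(J(x))=0$. This gives \eqref{gauge}. On $W$ we have $L_1u_f=f=L_2u_f$, so $c=1$ there.

Define $H(cJ^*f)=G_1(cJ^*f)-bJ^*G_2f$. On $C_c^\infty(\mU)$ we have $L_1H=HL_1=0$. The kernel of $H$ is thus annihilated by the elliptic operator $L_{1,x}+L_{1,y}^*$ on $\mU\times\mU$. It vanishes on $\mU\times W_0$, hence everywhere.
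\end{proof}

\section{Continuation of product solutions}\label{sec_product}

In this section we work in open subsets of Euclidean space. We call a smooth function $\phi$ \emph{$2$-convex} for an elliptic operator $P$ if, for some metric conformal to that of $P$, the Hessian of $\phi$ has positive trace on every tangent $2$-plane. Near a point where $d\phi\neq0$ this implies H\"ormander's bracket condition, and hence the Carleman estimate \cite[Theorem 8.3.1]{Ho}
\begin{equation}\label{carleman}
\tau^3\norm{e^{\tau\phi}v}_{L^2}^2+\tau\norm{e^{\tau\phi}\nabla v}_{L^2}^2\leq C\norm{e^{\tau\phi}Pv}_{L^2}^2
\end{equation}
for large $\tau$ and for $v$ supported in a small ball. The estimate is uniform under $C^\infty$ small perturbations of $P$, and it holds for systems with scalar principal part.

We will use \eqref{carleman} in the form of a maximum principle. Given $\tau_k\to\infty$ and a sequence $u=(u_k)$ of smooth functions, put
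\[
w[u](x)=\inf_{\delta>0}\ \limsup_{k\to\infty}\ \tau_k^{-1}\log\sup_{B(x,\delta)}|u_k|.
\]
This function is upper semicontinuous, and $\limsup\tau_k^{-1}\log\sup_{\mN}|u_k|\leq\max_{\mN}w[u]$ for compact $\mN$.

\begin{Lemma}\label{lem_max}
Let $P_k\to P$ in $C^\infty$ be elliptic operators, or systems with scalar elliptic principal part, and let $\phi$ be $2$-convex for $P$. Put $f_k=P_ku_k$. Then $w[u]+\phi$ has no local maximum at a point where $w[f]<w[u]<\infty$.
\end{Lemma}
\begin{proof}
Suppose that $x_0$ is such a point, and write $w=w[u]$. Subtracting a small multiple of $|x-x_0|^2$ from $\phi$ makes the maximum strict.

We first arrange that $d\phi(x_0)\neq0$. If $d\phi(x_0)=0$, we may assume that the Hessian at $x_0$ is invertible. It has an eigenvector $\xi$ with eigenvalue $\beta>0$. Let $\phi_t=\phi+t\xi\cdot(x-x_0)$ for $t>0$, and let $x_t$ maximize $w+\phi_t$ on a small closed ball. As $t\to0$ we have $x_t\to x_0$ and $w(x_t)\to w(x_0)$, so $w[f]<w$ at $x_t$. Also $\xi\cdot(x_t-x_0)\geq0$, whereas the only critical point of $\phi_t$ near $x_0$ is $x_0-t\xi/\beta+o(t)$. We replace $(\phi,x_0)$ by $(\phi_t,x_t)$ and make the maximum strict again.

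Let $a=(w+\phi)(x_0)$. Take a cutoff $\chi$, equal to $1$ near $x_0$, with such small support that $w[f]+\phi<a$ there. Interior estimates give $w[\nabla u]\leq\max(w,w[f])$. Hence $e^{\tau_k\phi}P_k(\chi u_k)=O(e^{\tau_k(a-\eps)})$ for some $\eps>0$. Now \eqref{carleman} and interior estimates give $(w+\phi)(x_0)<a$, a contradiction.
\end{proof}

Let $U$ and $O\subset D$ be bounded open sets. We say that $(U,O,D)$ has \emph{exponent} $\vartheta\in(0,1)$ for $P$ if there are a compact set $\mN\subset D$ and a function $\phi$, $2$-convex near $\mN$, such that
\[
\phi\leq1\text{ on }\mN,\qquad\phi\leq0\text{ on }\p\mN\setminus O,\qquad\overline U\subset O\cup\{x\in\mN:\phi(x)>\vartheta\}.
\]
A \emph{product solution} for $(P_1,P_2)$ is a function $K(x,y)$ with $P_{1,x}K=P_{2,y}K=0$. Product solutions have the unique continuation property, since $P_{1,x}+P_{2,y}$ is elliptic.

\begin{Lemma}[Continuation from a cross]\label{lem_cross}
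Let $(U_j,O_j,D_j)$ have exponent $\vartheta_j$ for $P_j$, where $\vartheta_1+\vartheta_2>1$. Let $K$ be a bounded product solution on $(D_1\times O_2)\cup(O_1\times D_2)$. Then there is a product solution $\tilde K$ on $U_1\times U_2$ with $|\tilde K|\leq C\sup|K|$ and $\tilde K=K$ on $U_1\times(U_2\cap O_2)$. This holds with one constant $C$ for all operators sufficiently close to $P_1,P_2$ in $C^\infty$.
\end{Lemma}
\begin{proof}
Omitting the index $j$, we first show that solutions in $D$ of operators close to $P$ satisfy
\begin{equation}\label{holder}
\sup_U|u|\leq C\norm{u}_{L^2(O)}^\vartheta\norm{u}_{L^2(D)}^{1-\vartheta}.
\end{equation}
Otherwise there are solutions $u_k$ of operators tending to $P$ with $\norm{u_k}_{L^2(D)}=1$ and $\sup_U|u_k|>k\norm{u_k}_{L^2(O)}^\vartheta$. Write $\sup_U|u_k|=ke^{-\vartheta\tau_k}$. Then $\tau_k\to\infty$, and $w=w[u]$ satisfies $w\leq0$ in $D$, $w\leq-1$ in $O$ and $\max_{\overline U}w\geq-\vartheta$. But $w+\phi\leq0$ on $\p\mN$, hence on $\mN$ by Lemma \ref{lem_max}. Thus $w<-\vartheta$ on $\overline U$, a contradiction.

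Let $\mathcal H$ be the Hilbert space of $L^2$ solutions of $P_1u=0$ in $D_1$, and let $\iota:\mathcal H\to L^2(O_1)$ be restriction. For $k\geq0$ let $\Pi_k$ be the spectral projection of $(\iota^*\iota)^{1/2}$ for the interval $(2^{-k-1},2^{-k}]$. Assume $|K|\leq1$, and put
\[
K_k(\,\cdot\,,y)=(\iota^*\iota)^{-1}\Pi_k\iota^*\big(K(\,\cdot\,,y)|_{O_1}\big),\qquad y\in D_2.
\]
This is a product solution on $D_1\times D_2$, and its norm in $\mathcal H$ is $O(2^k)$. For $y\in O_2$ it equals $\Pi_kK(\,\cdot\,,y)$ and has norm $O(1)$. For $x\in U_1$, \eqref{holder} therefore bounds $|K_k(x,y)|$ by $C2^{k(1-\vartheta_1)}$ on $D_2$ and by $C2^{-k\vartheta_1}$ on $O_2$. Applying \eqref{holder} in $y$ gives $|K_k|\leq C2^{k(1-\vartheta_1-\vartheta_2)}$ on $U_1\times U_2$. Let $\tilde K=\sum K_k$. The elements of $\ker\iota$ vanish on $U_1$ by \eqref{holder}, so $\tilde K=K$ when $y\in O_2$.
\end{proof}

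\begin{Lemma}[Continuation across a hypersurface]\label{lem_levi}
Let $\Theta(x,y)$ be smooth near the origin, with $\Theta(0,0)=0$ and $d_y\Theta(0,0)\neq0$. Suppose that $\Theta\geq\phi_1(x)+\phi_2(y)$, where $\phi_j$ is $2$-convex for $P_j$ and $\phi_j(0)=0$. Then a product solution defined near the origin in $\{\Theta>0\}$ extends to a full neighborhood of the origin.
\end{Lemma}
\begin{proof}
Fix small $\eps,\ell>0$ so that $\tilde\phi_j=\phi_j-\eps|z|^2$ is $2$-convex for $|z|\leq2\ell$. Let $0<3\delta<\eps\ell^2$, and then let $\eta>0$ be small. Define
\begin{gather*}
D_j=\{|z|<2\ell,\ \phi_j>\eta-\delta\},\qquad O_j=\{|z|<2\ell,\ \phi_j>\delta\},\\
\mN_j=\{|z|\leq\ell,\ |\tilde\phi_j+\eta|\leq\delta\}.
\end{gather*}
Since $\phi_j>\tilde\phi_j$ away from $0$, for small $\eta$ we have $\mN_j\subset D_j$, and $O_j$ contains $\{|z|\leq\ell,\ \tilde\phi_j\geq\delta-\eta\}$. It also contains $\mN_j\cap\{|z|=\ell\}$. Let $U_j$ be a small neighborhood of $\{|z|\leq\ell,\ \tilde\phi_j\geq0\}$. The weight $(\tilde\phi_j+\delta+\eta)/2\delta$ shows that $(U_j,O_j,D_j)$ has exponent $\frac12+\frac\eta{4\delta}$.

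On the cross we have $\Theta\geq\eta$, so the given solution $K$ is bounded there. Lemma \ref{lem_cross} gives $\tilde K$ on $U_1\times U_2$. If $\delta$ is small, the ray from $0$ in the direction $\nabla\phi_2(0)\neq0$ reaches $O_2$ within $\{|z|\leq\ell,\ \tilde\phi_2>0\}$. Unique continuation along this ray shows that $\tilde K=K$ in $\{\Theta>0\}$ near the origin.
\end{proof}

\section{Local determination of the coefficients}\label{sec_local}

We now prove the result that takes the place of analytic continuation.

\begin{Theorem}\label{thm_local}
Let $L_j=a_j^{kl}\p_k\p_l$, $j=1,2$, be elliptic near $0\in\R^n$, $n\geq2$, with $a_j(0)=I$ and $a_j^{nn}\equiv1$. Let $G_j(x,y)$ be smooth off the diagonal near $(0,0)$, with
\[
|G_j|\leq C|x-y|^{1-n},\qquad L_{j,x}G_j=L_{j,y}^*G_j=\delta(x-y).
\]
Suppose that $L_1=L_2$ in $\Omega$ and $G_1=G_2$ in $\Omega\times\Omega$, where $\Omega$ is an open ball with $0\in\p\Omega$. Then $L_1=L_2$ near $0$.
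\end{Theorem}

Write $B_t=B(0,t)$. Take the ball of radius $\lambda$ in $\Omega$ that touches $\p\Omega$ at $0$, and map it onto $B_1$ by a translation and a dilation. We keep the notation $L_j$, $G_j$ for the rescaled operators and kernels. It is enough to show that $E=L_1-L_2$ vanishes in $B_{3/2}$ for one value of $\lambda$. As $\lambda\to0$ we have $L_j\to\Delta$ and $E=O(\lambda^\infty)$ in $C^\infty_{\mathrm{loc}}(\R^n)$, since $a_1-a_2$ was flat at $0$. By interior estimates, on bounded sets
\begin{equation}\label{Gbounds}
|G_j|\leq C\lambda^{-1}|x-y|^{1-n},\qquad|E_xG_2|\leq O(\lambda^\infty)|x-y|^{-n-1}.
\end{equation}

\subsection{The mixed kernel}
For $1\leq t\leq3$ and $0<h\leq\frac14$ consider the connected set
\[
\mD(t,h)=\{(x,y):|x|<t,\ |y|<5,\ |x-y|>h\}.
\]
We denote by $K$ the product solution for $(L_1,L_2^*)$ that equals $G_2$ when $|x|<1$, on any such set where it exists. It is unique. The difference $H=K-G_2$ satisfies
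\begin{equation}\label{Heq}
L_{1,x}H=-E_xG_2,\qquad L_{2,y}^*H=0.
\end{equation}
We will study the property
\[
\mP(t,h):\qquad K\text{ exists on }\mD(t,h),\text{ and }|H|\leq1\text{ there.}
\]
It holds for $t=1$, and it persists when $t$ decreases or $h$ increases.

\begin{Lemma}\label{lem_initial}
Fix $h$. For small $\lambda$ the kernel $K$ exists on $\mD(3,h)$, and $H=O(\lambda^\infty)$ there.
\end{Lemma}
\begin{proof}
Let $x_0\neq0$ and $y_0\neq x_0$. For small $p\neq0$ put
\[
\varphi(z)=\log|z|-\log|z-p|.
\]
Since $\varphi(z)=p\cdot z/|z|^2+O(|p|^2)$ for $z\neq0$ and $\varphi(0)=-\infty$, we can choose $p$ and numbers $s\neq0$, $s'$ with $\varphi(y_0)<s<s'<\varphi(x_0)<\infty$. Let $X$ be a small ball about $x_0$ on which $\varphi>s'$, and let $V=\{\varphi<s\}\cap B_R$, where $R>6$ is arbitrary.

Take $a>|s|+|s'|$ so large that the balls $O_1=\{\varphi>a\}$ and $O_2=\{\varphi<-a\}$ lie in $B_1$. For small $\eps>0$ put $D_1=\{\varphi>\eps-a\}\cap B_{R'}$ and $D_2=\{\varphi<a-\eps\}\cap B_{R'}$. The functions $G_1$ on $D_1\times O_2$ and $G_2$ on $O_1\times D_2$ agree on the overlap. They form a product solution of size $O(\lambda^{-1})$. Consider the weights
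\[
\phi_1=\varphi+\delta(|z-p|^{-2}-\log|z-p|),\qquad\phi_2=-\varphi+\delta(|z|^{-2}-\log|z|).
\]
After inversion about $p$ and $0$ respectively, each has the form $\log|\zeta-\zeta_0|+\delta(|\zeta|^2+\log|\zeta|)$ plus a constant. The Hessian of $\log|\zeta|$ has eigenvalues $|\zeta|^{-2}(-1,1,\dots,1)$, so both weights are $2$-convex for $\Delta$. The sets $\mN_j=\{2\eps-a\leq\phi_j\leq a+\eps\}$ are compact in $\R^n\setminus\{0,p\}$. If $\delta$ is small and then $R'$ is large, we have
\[
\mN_j\subset D_j,\quad\{\phi_j\geq a+\eps\}\subset O_j,\quad\phi_1>s'-\eps\text{ on }\overline X,\quad\phi_2>-s-\eps\text{ on }\overline V.
\]
Thus $(X,O_1,D_1)$ and $(V,O_2,D_2)$ have exponents $\frac{a+s'-3\eps}{2a-\eps}$ and $\frac{a-s-3\eps}{2a-\eps}$. Their sum exceeds $1$ if $5\eps<s'-s$. For small $\lambda$, Lemma \ref{lem_cross} gives a product solution of size $O(\lambda^{-1})$ on $X\times V$ that equals $G_1$ for $y$ near $0$.

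Cover $\{\frac12\leq|x|\leq4,\ |y|\leq6,\ |x-y|\geq h/2\}$ by finitely many sets $X\times\{\varphi<s\}$. The second factors are round balls in the sphere $\R^n\cup\{\infty\}$ that contain $0$ and whose boundaries avoid $\infty$. For large $R$, the sets $V$ and their pairwise intersections are therefore connected. By unique continuation in $y$, the solutions agree with one another, and with $G_2$ when $|x|<1$. This defines $K$ on $\{|x|<4,\ |y|<6,\ |x-y|>h/2\}$.

Finally let $\lambda_k\to0$ and $\tau_k=\log(1/\lambda_k)$. Then $w[H]\leq1$, and $w[(L_{1,x}+L_{2,y}^*)H]=-\infty$ by \eqref{Gbounds}. Suppose that $w[H]=-\infty$ near $z_0\in\R^{2n}$ and that $\overline{B(z_0,r)}$ lies in the domain. Lemma \ref{lem_max} with the weight $\beta|z-z_0|^{-2}$ gives $w[H]\leq1+\beta(r^{-2}-|z-z_0|^{-2})$ in this ball for every $\beta>0$. Starting from $\{|x|<1\}$ we obtain $w[H]\equiv-\infty$, as claimed.
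\end{proof}

From now on $\lambda$ is so small that $|H|\leq\lambda$ on $\mD(3,\frac14)$. Suppose that $K$ exists on $\mD(t,h)$, that $|x|<t$, and that $L_2u=0$ in $B(x,4h)$. Define
\[
Tu(x)=\int H(x,y)L_2(\chi u)(y)\,dy,
\]
where $\chi\in C_c^\infty(B(x,3h))$ equals $1$ on $B(x,2h)$. By \eqref{Heq} this does not depend on $\chi$ or $h$. With $G_2$ in place of $H$ the integral equals $u(x)$. Hence
\begin{equation}\label{Teq}
L_1Tu=-Eu,\qquad|Tu(x)|\leq C\sup_{\mD(t,h)}|H|\sup_{B(x,4h)}|u|.
\end{equation}
Thus $u\mapsto u+Tu$ transfers solutions for $L_2$ to solutions for $L_1$. Since $Tu=0$ in $B_1$, unique continuation shows that $T$ annihilates affine functions.

Call $u$ \emph{normalized} if $L_2u=0$ and $|u|\leq1$ in $B_5$. For such $u$, \eqref{Teq} shows that $Tu$ is bounded in $C^\infty(B_{5/2})$, uniformly in $\lambda$. Subtracting an affine Taylor polynomial we also get
\begin{equation}\label{Th2}
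\mP(t,h)\quad\Longrightarrow\quad|Tu|\leq Ch^2\text{ in }B_t.
\end{equation}

Let $I_\ell=\{\alpha:|\alpha|\leq\ell,\ \alpha_n\leq1\}$. Since $a_2^{nn}=1$, the derivatives $\p^\alpha u(x)$, $\alpha\in I_\ell$, determine the $\ell$-jet of a solution. Let $u_\beta$, $\beta\in I_\ell$, solve the Dirichlet problem for $L_2$ in $B_5$, with boundary values from a basis of the harmonic polynomials of degree at most $\ell$. They converge to these polynomials as $\lambda\to0$, and their span contains the affine functions. For $\lambda$ small, depending on $\ell$,
\begin{equation}\label{jets}
\text{the matrix }(\p^\alpha u_\beta(x))_{\alpha,\beta\in I_\ell}\text{ has a uniformly bounded inverse in }B_3.
\end{equation}

The key step is the following concavity property of $\mP$.

\begin{Proposition}\label{prop_key}
There are an integer $A\geq2$ and $\lambda_0,h_0>0$ with the following property. Let $\lambda<\lambda_0$, $h<h_0$ and $\tau=\log(1/h)$. If
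\begin{equation}\label{hyp}
1\leq t<t+4\rho\leq2,\qquad4\rho\geq1/\tau,\qquad\mP(t+4\rho,h^{1/A}),\qquad\mP(t,h^A),
\end{equation}
then $\mP(t+2\rho,h)$ holds.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{thm_local}]
Let $h_k=\exp(-A^k)$, and let $t_k$ be the largest $t\in[1,2]$ for which $\mP(t,h_k)$ holds. The gaps $\gamma_k=t_{k-1}-t_k$ are nonnegative and summable. Fix a large $k_0$ with $h_{k_0}<h_0$. If $k\geq k_0$ and $\gamma_k\geq A^{-k}$, apply Proposition \ref{prop_key} with $h=h_k$, $t=t_{k+1}$ and $t+4\rho=t_{k-1}$. It gives $\gamma_{k+1}\geq\gamma_k$. Iterating this contradicts summability. Hence $\gamma_k<A^{-k}$ for all $k\geq k_0$.

By Lemma \ref{lem_initial} we can fix $\lambda<\lambda_0$ so that $t_{k_0}=2$. Then $t_k\geq3/2$ for all $k$. By \eqref{Th2} and \eqref{Teq}, $Eu=0$ in $B_{3/2}$ for all normalized $u$. Since $E$ has no term $\p_n^2$, \eqref{jets} gives $E=0$ there.
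\end{proof}

In the rest of the section we assume \eqref{hyp}. The parameters $\lambda$ and $h$ are small depending on $A$, and $o(1)$ refers to $\lambda,h\to0$ with $A$ fixed.

\subsection{Smallness of the transfer error}

\begin{Lemma}\label{lem_small}
In $B_{t+3\rho}$ one has $|Tu|\leq h^{A/400}$ for all normalized $u$. The coefficients of $E$ and their first derivatives satisfy the same bound.
\end{Lemma}
\begin{proof}
Suppose that this fails along a sequence with $\lambda,h\to0$. We omit the index of the sequence. Choose $x_0$ with $|x_0|\leq t-\rho$ within distance $4\rho$ of the point of failure, and write $x=x_0+\rho z$. We form $w[\,\cdot\,]$ in the ball $|z|<5$, with $\tau=\log(1/h)$. Powers of $\rho$ do not affect it. For a sequence $f$ that is bounded in $C^\infty$, interpolation gives $w[\p f]\leq w[f]$.

\emph{Step 1: approximation by a differential operator.} Let $\ell=A^2$. By \eqref{jets} there is a unique $P=\sum_{\alpha\in I_\ell}p_\alpha(x)\p^\alpha$ with $Pu_\beta=Tu_\beta$ for all $\beta\in I_\ell$. Its coefficients are bounded in $C^\infty$. They vanish for $|\alpha|\leq1$, because $T$ annihilates affine functions. Put $w=\max_\alpha w[p_\alpha]$. By \eqref{Th2},
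\[
w<0\text{ for }|z|<5,\qquad w\leq-2A\text{ for }|z|<1.
\]
Since $Eu_\beta=-L_1Pu_\beta$, we have $w[E]\leq w$. Given a normalized $u$ and a point $x$, subtract the combination of the $u_\beta$ with the same $\ell$-jet at $x$. Then \eqref{Teq} gives $|(T-P)u(x)|\leq Ch^{(\ell+1)/A}$, so that
\begin{equation}\label{TP}
w[(T-P)u]\leq-A.
\end{equation}
To reach a contradiction it is thus enough to prove $w\leq-A/350$ for $|z|\leq4$.

Let $\phi=\frac A4(|z|^{-2}-\frac4{81})$ on the annulus $\frac12\leq|z|\leq\frac92$. This weight is $2$-convex for $\Delta$, it satisfies $\phi<A$, and $\phi>A/350$ for $|z|\leq4$. On the boundary of the annulus $w+\phi<0$. It remains to exclude a positive interior maximum of $w+\phi$. At such a point $z_1$ we would have $-A<w(z_1)<0$.

\emph{Step 2: the equation for the leading coefficient.} Put $p_m(x,\xi)=\sum_{|\alpha|=m}p_\alpha\xi^\alpha$, and let $m\geq2$ be the largest index with $w[p_m](z_1)=w(z_1)$. Then $w[p_m]+\phi$ has a local maximum at $z_1$.

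Modulo operators of the form $P'L_2$, every differential operator has a unique reduced form, which involves only derivatives with $\alpha_n\leq1$. Reduction does not increase the order. On solutions,
\[
(E+[L_2,P]+EP)u=(E+L_1P)u=-L_1(T-P)u.
\]
By \eqref{TP}, and \eqref{jets} with $\ell+2$ in place of $\ell$, each coefficient $f$ of the reduced form of $E+[L_2,P]+EP$ has $w[f]\leq-A$.

Consider the terms of order $m+1\geq3$. Neither $E$ nor the commutators involving $p_{m'}$ with $m'<m$ contribute. The commutator involving $p_m$ contributes
\[
\mK p_m=\p_\xi a\cdot\p_xp_m-\p_xa\cdot\p_\xi p_m\mod a,\qquad a=a_2^{kl}\xi_k\xi_l,
\]
where we take the remainder as a polynomial in $\xi_n$. The other terms are linear in derivatives of the $p_{m'}$ with $m'>m$, or come from $EP$. Hence at $z_1$
\begin{equation}\label{killing}
w[\mK p_m]\leq\max\Big(-A,\ 2w,\ \max_{m'>m}w[p_{m'}]\Big)<w[p_m].
\end{equation}
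In the variable $z$, the operator $\rho\mK$ converges to $\mK_0p=2\xi\cdot\p_zp\mod|\xi|^2$.

\emph{Step 3: the case $n\geq3$.} The solutions of $\mK_0p=0$ are the conformal Killing tensors of rank $m$ on $\R^n$. They form a finite dimensional space \cite{DS,Ea}. So for some $l$ there is no nonzero solution that is a homogeneous polynomial of degree $l$ in $z$. This means that $|\nabla_z^lp|\leq C|\nabla_z^{l-1}\mK_0p|$ pointwise for all $p$. Far along the sequence we therefore have
\[
|\nabla_z^lp_m|\leq C\sum_{i<l}\big(|\nabla_z^ip_m|+|\nabla_z^i\mK p_m|\big).
\]
Gronwall's inequality on segments, together with \eqref{killing}, gives $w[p_m](z_1)\leq w[p_m](z)$ for all $z$ near $z_1$. Then $\phi$ has a local maximum at $z_1$, which is false.

\emph{Step 4: the case $n=2$.} Let $\zeta(x)=(1,\zeta_2(x))$ be the zero of $a$ near $(1,i)$. The complex number $q=p_m(x,\zeta(x))$ determines the two real coefficients of $p_m$, and $w[q]=w[p_m]$. We have $\rho(\mK p_m)(x,\zeta)=Yq$ up to terms of order zero in $q,\bar q$ whose coefficients tend to $0$. Here $Y$ is a complex vector field tending to $2(\p_{z_1}+i\p_{z_2})$. Applying $\bar Y$ gives a system for $(\operatorname{Re}q,\operatorname{Im}q)$ with scalar principal part, which tends to $4\Delta$. Now \eqref{killing} contradicts Lemma \ref{lem_max}.
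\end{proof}

\subsection{An estimate in negative curvature}
Next we continue $K$ closer to the diagonal, with a polynomial bound. In this subsection the constants $C$ depend only on $n$, and in particular not on $A$. Let $g_j$ be the metric of $L_j$. Put $\eta=h^{1/A}$ and
\[
\sigma(x)=\frac{t+3\rho-|x|}\rho,\qquad\psi=\tau(5e^\sigma-10),\qquad\tilde g_j=e^{2\psi}g_j.
\]
We work in the region
\[
\mR=\{(x,y):0<\sigma(x)<4,\ 0<|x-y|<4\eta\}.
\]
There $|\psi(x)|\leq263\tau$, and derivatives of $\psi$ of order $k\geq1$ are $O(\tau^{2k})$. Also $\psi\leq-\tau$ for $\sigma\leq\frac12$, and $\psi\geq\frac72\tau$ for $\sigma\geq1$.

The sectional curvature of $\tilde g_2$ on a plane $\Pi$ is given, in terms of $g_2$, by
\[
e^{2\psi}\operatorname{Sec}_{\tilde g_2}(\Pi)=\operatorname{Sec}_{g_2}(\Pi)-\tr_\Pi\nabla^2\psi-\big|d\psi|_{\Pi^\perp}\big|^2.
\]
Since $5\tau e^\sigma\geq1$, the right side is at most
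\[
C-5\tau e^\sigma\rho^{-2}\big(\big|d|x|\big|^2-\rho\tr_\Pi\nabla^2|x|\big).
\]
The bracket is at least $\frac13-o(1)$, because $\rho\leq\frac14$ and $|x|\geq\frac34-o(1)$. Hence $\operatorname{Sec}_{\tilde g_2}\leq-2e^{-2\psi}$.

Let $r(x,y)$ be the length of the short $\tilde g_2$-geodesic from $x$ to $y$, and let $\kappa=e^{-2\psi(x)}$. Unless stated otherwise, norms, derivatives and integrals on $\mR$ refer to $\tilde g_2\oplus\tilde g_2$. After dilating by $\tau^2$ about $x$ and multiplying by a constant, the metrics $\tilde g_2$ form a bounded and uniformly elliptic family in $C^\infty$. The two points are then at distance $\tau^2|x-y|=o(1)$. Thus $r$ is smooth on $\mR$, it has positive derivative in $y$ along rays from $x$, and
\[
\kappa r^2=(1+o(1))|x-y|^2,\qquad|\nabla^2r|+|\nabla\log\kappa|\leq C/r.
\]
The smooth function $\Delta_xr^2-2n$ vanishes to second order on the diagonal, so its antisymmetric part vanishes to third order. Therefore
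\begin{equation}\label{boxr}
|\Delta_xr-\Delta_yr|\leq C(\tau^2|x-y|)^3/r=o(\kappa r).
\end{equation}

For a vector $X=(X_1,X_2)$, let $X^\perp$ consist of the components of $X_1$ and $X_2$ normal to the geodesic. Let $Y$ be the Jacobi field with these end values. The curvature along the geodesic is at most $-\kappa$, and the second variation formula gives
\begin{equation}\label{hess}
\nabla^2r(X,X)\geq\int_0^r\big(|Y'|^2+\kappa|Y|^2\big)\geq\tfrac14\kappa r|X^\perp|^2.
\end{equation}
The last step uses $\kappa r^2\leq1$ and the bound $|Y|^2\leq\frac2r\int|Y|^2+2r\int|Y'|^2$ at each endpoint.

On $\{r\geq1\}$ we have $\sigma(x)>\frac12$ and $|x-y|\geq h^{264}$. There $\kappa^{\pm1}$, $r$, $\tilde g_j^{\pm1}$ and their coordinate derivatives of order at most two are $O(h^{-C})$. By Lemma \ref{lem_small}, replacing $\tilde g_2$ by $\tilde g_1$ in the $x$ variable changes the metric, its connection, $|dr|^2$ and $\nabla|dr|^2$ by $O(h^{A/400-C})$. We take $A$ so large that the resulting errors are $o(\kappa)$, and we call them \emph{negligible}.

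\begin{Lemma}\label{lem_energy}
There is an integer $m=m(n)$ with the following property. Let $s\geq1$ and $\mu=(r-s)_+^m$. If $v$ is smooth and compactly supported in $\mR\cap\{r\geq s\}$, then
\[
\int\mu v^2\,dx\,dy\leq h^{-C}\int\mu\big(|L_{1,x}v|^2+|L_{2,y}^*v|^2\big)\,dx\,dy.
\]
\end{Lemma}
\begin{proof}
For a metric $\mathbf g$ of any signature and a vector field $X$ vanishing on $\{r=s\}$, the divergence theorem gives
\begin{equation}\label{rellich}
\int\Big(\langle\nabla_{\nabla v}X,\nabla v\rangle-\tfrac12(\operatorname{div}X)\langle\nabla v,\nabla v\rangle\Big)=-\int(\Delta_{\mathbf g}v)\,Xv,
\end{equation}
where everything refers to $\mathbf g$. We apply this to two metrics, whose volume densities are $1+o(1)$ times that of $\tilde g_2\oplus\tilde g_2$. Write
\[
\omega=\kappa r\mu,\qquad I=\int\omega|\nabla v|^2,\qquad f=|\Delta_{\tilde g_1,x}v|+|\Delta_{\tilde g_2,y}v|.
\]
Let $v_1$ and $v_2$ be the derivatives of $v$ along the unit vectors $\nabla_xr$ and $\nabla_yr$. Then $|\nabla v|^2=v_1^2+v_2^2+|\nabla^\perp v|^2$.

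\emph{Step 1: tangential derivatives.} Take $\mathbf g^{-1}=|d_xr|_{\tilde g_1}^{-2}\tilde g_1^{-1}\oplus(-\tilde g_2^{-1})$, and let $Z$ be the $\mathbf g$-gradient of $r$. Then $Zr=0$ exactly. For $X=\mu Z$ we thus have $\operatorname{div}X=\mu\Delta_{\mathbf g}r$. Up to errors that are negligible in $C^1$, $\mathbf g$ equals $\tilde g_2\oplus(-\tilde g_2)$, which has the same connection as $\tilde g_2\oplus\tilde g_2$. So \eqref{boxr}, \eqref{hess} and \eqref{rellich} give
\[
\int\Big(\mu'(Zv)^2+\tfrac14\omega|\nabla^\perp v|^2\Big)\leq o(1)I+C\int\mu f|Zv|.
\]
We have $\mu'\geq m\mu/r\geq\omega$ and $Zv=v_1-v_2+o(1)|\nabla v|$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{tang}
\int\omega\big((v_1-v_2)^2+|\nabla^\perp v|^2\big)\leq o(1)I+\frac Cm\int r\mu f^2.
\end{equation}

\emph{Step 2: the remaining derivative.} Take $\mathbf g=\tilde g_1\oplus\tilde g_2$ and $X=\kappa\gamma(r)\nabla r$, where $\gamma'=r\mu$ and $\gamma(s)=0$. Then $\kappa\gamma\leq r\omega/m$. Up to $o(1)\omega|\nabla v|^2$, the terms of \eqref{rellich} containing $\gamma'$ are
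\[
\omega\big((v_1+v_2)^2-|\nabla v|^2\big)=\omega\big(|\nabla v|^2-2|\nabla^\perp v|^2-(v_1-v_2)^2\big).
\]
The other terms on the left are bounded by $\frac Cm\omega|\nabla v|^2$. The integrand on the right is bounded by $\frac Cm(\omega|\nabla v|^2+r\mu f^2)$. Together with \eqref{tang} this gives, for large $m$,
\begin{equation}\label{full}
I\leq\frac Cm\int r\mu f^2,
\end{equation}
with $C$ independent of $m$.

\emph{Step 3: lower order terms.} Apply the divergence theorem to $\kappa^2\gamma v^2\nabla_yr$. Since $\Delta_yr\geq0$, we get
\begin{equation}\label{hardy}
\int\kappa\omega v^2\leq4\int\kappa r^2\omega|\nabla v|^2\leq C\eta^2I.
\end{equation}
The conformal transformation law of the Laplacian gives
\[
e^{-\frac{n+2}2\psi}L_1e^{\frac{n-2}2\psi}=\Delta_{\tilde g_1}+Y_1+V_1,\qquad|Y_1|^2\leq C\kappa,\quad|V_1|\leq C\tau^4\kappa,
\]
with a vector field $Y_1$ and a function $V_1$. The same holds for $L_2^*$ and $\tilde g_2$. By \eqref{hardy}, these lower order terms contribute at most $\frac Cm(1+\tau^8\eta^2)I$ to the right side of \eqref{full}. We fix $m$ so large that they are absorbed. Then \eqref{full} holds for the conjugated operators. Apply it, with \eqref{hardy}, to $e^{-\frac{n-2}2(\psi(x)+\psi(y))}v$. All weights and densities other than $\mu$ lie between $h^C$ and $h^{-C}$, and the lemma follows.
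\end{proof}

\begin{Lemma}\label{lem_poly}
There is an integer $N=N(n)$ such that, for all large $A$, the kernel $K$ exists on $\mD(t+2\rho,h^2)$ and $|H|\leq h^{-N}$ there.
\end{Lemma}
\begin{proof}
Let $A\geq300$. By \eqref{hyp}, $K$ exists and $|H|\leq1$ on
\[
\mD_\infty=\mD(t+3\rho,\eta)\cup\mD(t,h^{300}).
\]
For $s\geq1$ let $\mD_s=\mD_\infty\cup(\mR\cap\{r>s\})$. Moving $y$ away from $x$ along a ray shows that $\mD_s$ is connected. The set $(\mR\cap\{r\geq1\})\setminus\mD_\infty$ is compact, since $\frac12\leq\sigma\leq3$ and $h^{264}\leq|x-y|\leq\eta$ on it. In particular $\mD_s=\mD_\infty$ for large $s$.

Let $s$ be the infimum of the parameters for which $K$ extends to $\mD_s$. By uniqueness the infimum is attained. Suppose that $s>1$, and let $(x_0,y_0)\notin\mD_\infty$ be a point with $r=s$. Choose $\phi_1$ and $\phi_2$ vanishing at $x_0$ and $y_0$, with differentials $d_xr$ and $d_yr$ there, and with $\tilde g_2$-Hessians
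\[
X\mapsto\tfrac1{16}\kappa r\big(2|X^\perp|^2-|X-X^\perp|^2\big).
\]
The traces on $2$-planes are at least $\kappa r/16$. Passing to $\tilde g_1$ causes a negligible error, so $\phi_1$ and $\phi_2$ are $2$-convex for $L_1$ and $L_2^*$ near these points. By \eqref{hess}, $r-s\geq\phi_1+\phi_2$ near $(x_0,y_0)$. Lemma \ref{lem_levi} extends $K$ from $\{r>s\}$ to a neighborhood of this point.

Take the neighborhood to be a box in the coordinates $(x,(y-x)/|y-x|,r)$. From any point in the intersection of a box with $\mD_s$ or with another box, we can increase $r$ beyond $s$ within that intersection. By unique continuation the extensions therefore fit together. By compactness $K$ extends to $\mD_{s'}$ for some $s'<s$, a contradiction. Thus $K$ exists on $\mD_1$.

Let $\chi$ be a product of fixed cutoffs in $\sigma$ and $|x-y|/\eta$. We take $\chi=1$ where $\sigma\leq\frac{13}4$ and $|x-y|\leq2\eta$, and $\chi=0$ where $\sigma\geq\frac{15}4$ or $|x-y|\geq3\eta$. If $r\geq2$ at a point of $\operatorname{supp}\nabla\chi$, then the Euclidean ball of radius $h^{300}$ about it lies in $\mD_\infty$. There $H$ and its gradient are $O(h^{-C})$, by \eqref{Gbounds} and \eqref{Heq}. Lemma \ref{lem_energy} with $s=2$ and $v=\chi H$ now gives
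\[
\int_{r\geq3}|\chi H|^2\,dx\,dy\leq h^{-C}.
\]
On the Euclidean ball of radius $h^3$ about any point of $\mD(t+2\rho,h^2)\setminus\mD_\infty$ we have $\chi=1$ and $r\geq3$. Interior estimates for \eqref{Heq} finish the proof.
\end{proof}

\subsection{Recovery of the uniform bound}
We now combine the polynomial bound with the smallness of $T$.

\begin{proof}[Proof of Proposition \ref{prop_key}]
Let $k=N+n$, and fix $A\geq400(k+n+1)$ so large that Lemma \ref{lem_poly} applies. Let $|x|<t+2\rho$, and suppose that $L_2u=0$ and $|u|\leq1$ in $B(x,h/2)$. By \eqref{jets} there is a solution $\tilde u$ in $B_5$, of size $O(h^{-k})$, with the same $k$-jet at $x$. Taylor's formula gives $|u-\tilde u|\leq Ch^{k+1}$ in $B(x,4h^2)$. Apply \eqref{Teq} and Lemma \ref{lem_poly} to $u-\tilde u$, and Lemma \ref{lem_small} to $\tilde u$. This yields
\begin{equation}\label{reset}
|Tu(x)|\leq Ch^{k+1-N}+Ch^{A/400-k}\leq Ch^{n+1}.
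\end{equation}

We must bound $H(x,y)$ for $h<|x-y|\leq\frac14$. Let $u$ solve $L_2u=\delta_y$ in $B_5$ with zero boundary values. Since $L_2^*$ is close to $\Delta$, its Dirichlet inverse is uniformly bounded on $L^\infty$. Hence $\norm u_{L^1}\leq C$, and $|u(z)|\leq C|z-y|^{-n}$ in $B_4$. Let $\chi_0\in C_c^\infty(B_4)$ equal $1$ on $B_3$, and let $\chi$ be the cutoff defining $Tu(x)$ at scale $h^2$. Pairing $H(x,\,\cdot\,)$ with $L_2((\chi_0-\chi)u)$ gives zero, that is,
\[
H(x,y)=Tu(x)-\int H(x,z)[L_2,\chi_0]u(z)\,dz.
\]
The first term is $O(h)$ by \eqref{reset}. The second is $O(\lambda)$, since $|x-z|>\frac14$ in the integral. Thus $|H(x,y)|\leq1$ for small $\lambda$ and $h$.
\end{proof}

\section{Uniqueness for linear equations}\label{sec_linear}

\subsection{Interior measurements}

\begin{proof}[Proof of Theorem \ref{thm_lin}]
If $J$, $b$, $c$ exist, then $u_f^1=bJ^*u_f^2$ for $f\in C_c^\infty(W)$, so the data agree. Conversely, assume that the data agree, and use the notation of Section \ref{sec_poisson}. We claim that $\mU=\Mi_1$.

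If not, there is a coordinate ball $\Omega\subset\mU$ whose boundary contains a point $x_1\in\Mi_1\setminus\mU$. Choose $p_i\in\Omega$ with $p_i\to x_1$ and $J(p_i)\to x_2\in M_2$. Neither $x_1$ nor $x_2$ lies in $\overline{W_0}$, since $J$ is injective and is the identity on $W$. Choose sources in $W_0$ as in Lemma \ref{lem_coords} for both points, and let $V^j=(v_1^j,\dots,v_n^j)$.

Near $p_i$ we have $V^1=V^2\circ J$, and $J$ is conformal by \eqref{gauge}. The Gram matrices $g_j(dv_k^j,dv_l^j)$ at $p_i$ and $J(p_i)$ are therefore proportional. So are their nonzero limits at $x_1$ and $x_2$. The first limit has rank $n$, while the second has rank $n-1$ if $x_2\in\p M_2$. Thus $x_2$ is an interior point, and both $V^j$ are charts.

After a linear change of the sources, $V^j(x_j)=0$ and the Gram matrices at $x_j$ are multiples of $I$. Restrict both charts so that their image is the same small ball. On a small connected neighborhood $\Omega'$ of $x_1$ in $\Omega$ we have $J=(V^2)^{-1}\circ V^1$. Indeed, the set where this holds is closed and nonempty. It is also open, being the preimage under $J$ of the domain of $V^2$.

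In these charts define
\[
\hat L_jv=\beta_jL_j(u_{f_0}^jv),\qquad\hat G_jf=(u_{f_0}^j)^{-1}G_j(f/\beta_j),
\]
where $\beta_j$ makes the coefficient of $\p_n^2$ equal to $1$. The operators $\hat L_j$ annihilate affine functions, so they have no lower order terms. By Lemma \ref{lem_green}, they agree on $V^1(\Omega')$, and the kernels of $\hat G_j$ agree on $V^1(\Omega')\times V^1(\Omega')$. The kernels satisfy the bound in Theorem \ref{thm_local}, because $\hat G_j$ is pseudodifferential of order $-2$. As $V^1(\Omega')$ contains a ball touching $0$, the theorem gives $\hat L_1=\hat L_2$ near $0$. By unique continuation, $u_f^1/u_{f_0}^1=u_f^2/u_{f_0}^2$ in a fixed neighborhood of $0$ for all $f\in C_c^\infty(W_0)$. Hence $x_1\in\mU$, a contradiction.

Exchanging the manifolds shows that $J:\Mi_1\to\Mi_2$ is a diffeomorphism. Since $R_1(x)$ and $R_2(J(x))$ are proportional, \eqref{separate} and compactness show that $J$ extends to a homeomorphism $M_1\to M_2$. At corresponding boundary points choose sources as in Lemma \ref{lem_coords}(b). On both boundaries $v_n=\beta(v')$ with the same function $\beta$, and $v_n-\beta(v')$ is $\varrho^2$ times a smooth nonvanishing function. Thus
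\[
\big(v',\ |v_n-\beta(v')|^{1/2}\big)
\]
is a smooth boundary chart on each manifold, and $J$ is the identity in these charts. It follows that $b=u_{f_0}^1/J^*u_{f_0}^2$ is smooth and nonzero up to the boundary. Comparing principal parts in \eqref{gauge} gives the same for $c$. Both are positive by connectedness.
\end{proof}

\subsection{Boundary measurements}
We reduce boundary data to interior data by attaching a cap, as in \cite{LaU,OA1}. Quotient coordinates fix the gauge, which makes the boundary determination short.

\begin{proof}[Proof of Theorem \ref{thm_bdry}]
Sufficiency is immediate. Assume that $\Lambda_1=\Lambda_2$, and let $u_f^j$ now denote the solution with boundary value $f$.

We recall the standard factorization at the boundary \cite[Chapter III]{Tr}, \cite{LeU}. Let $L=\p_n^2+P_1\p_n+P_2$ be elliptic in $\{x_n\geq0\}$ with principal matrix $a$, where $P_i$ is tangential of order $i$. There is a smooth family $B(x_n)$ of classical tangential pseudodifferential operators of order one with
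\begin{equation}\label{riccati}
\p_nB+B^2+P_1B+P_2=0,\qquad\p_nu_f|_{x_n=0}=B(0)f
\end{equation}
modulo smoothing operators. With indices summed from $1$ to $n-1$, its principal symbol is
\begin{equation}\label{symbol}
-ia^{nk}\xi_k-\gamma,\qquad\gamma=\big(a^{kl}\xi_k\xi_l-(a^{nk}\xi_k)^2\big)^{1/2}.
\end{equation}
This is not linear in $\xi$. Hence the $1$-jets of the $u_f^j$ at a point of $\Gamma$ satisfy no linear relation, and they can be prescribed freely.

Fix $x_0\in\Gamma$, and identify collars so that $\nu_1=\nu_2$. Corresponding solutions then have the same $1$-jets on $\Gamma$. Choose $f_0,\dots,f_n$ with $f_0(x_0)=1$ so that $V^j=(u_{f_k}^j/u_{f_0}^j)_{k=1}^n$ are charts near $x_0$. We change the identification to $(V^2)^{-1}\circ V^1$, which agrees with the old one to first order along $\Gamma$. In common boundary coordinates put $\hat L_j=\beta_jL_ju_{f_0}^j$, normalized by $a_j^{nn}=1$. Extend both factors from a neighborhood of $x_0$ to positive functions on $M_j$. The new boundary maps agree near $x_0$. Both $\hat L_j$ annihilate $1$ and $V^1$ there, so the difference of their lower order coefficients is a smooth linear function of $a_1-a_2$.

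Let $\delta_1+\delta_0+\cdots$ be the symbol of $B_1-B_2$ for these operators. All its terms vanish on $\{x_n=0\}$. Since \eqref{symbol} determines $a$ smoothly, $a_1-a_2$ and $\delta_1$ vanish there to the same order. Suppose that they are $O(x_n^k)$, $k\geq1$. Subtracting the equations \eqref{riccati} gives, by induction on $i=0,\dots,k-1$,
\[
\delta_{1-i}=O(x_n^{k-i}),\qquad2\gamma\delta_{-i}=\p_n\delta_{1-i}+O(x_n^{k-i}).
\]
Thus $\p_n^k\delta_1=(2\gamma)^k\delta_{1-k}=0$ on the boundary. It follows that $\hat L_1-\hat L_2$ is flat on $\Gamma$ near $x_0$.

Enlarge both manifolds by moving the boundary to $x_n=-\eps\chi(x')$, where $\chi\geq0$ is a bump function near $x_0$. Extend $\hat L_1$ and $\hat L_2$ smoothly by the same operator in the cap. For small $\eps$ the Dirichlet problems remain uniquely solvable, as one sees by pulling them back to $M_j$. Take a solution on the first enlarged manifold with source in the cap. Replace it inside $M_1$ by the solution for $\hat L_2$ in $M_2$ with the same boundary values. The Cauchy data match, so we obtain the solution on the second enlarged manifold. Hence the source-to-solution maps agree on the cap.

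Theorem \ref{thm_lin} gives a diffeomorphism that fixes the cap, and so maps $M_1$ onto $M_2$. Undoing the normalizations we obtain \eqref{gauge}, with the required boundary conditions on $\{\chi>0\}$. Uniqueness for the Cauchy problem gives $u_f^1=bJ^*u_f^2$ for all $f\in C_c^\infty(\Gamma)$. Restricting this to $\Gamma$ gives $J=\Id$ and $b=1$ there. Applying $\nu_1$ gives $\nu_1b=0$ and $J_*\nu_1=\nu_2$, since the $1$-jets of $u_f^2$ are arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_pot}]
The second order terms in \eqref{gauge} give $J^*g_2=(c/b)g_1$. The first order terms show that $c/b$ is a constant multiple of $b^{4/(n-2)}$, and the constant is $1$ because $J_*\nu_1=\nu_2$. Taking $u=1$ gives the formula for $q_2$.

If the Riemannian manifolds coincide, then $dJ=\Id$, $b=1$ and $db=0$ on $\Gamma$. Thus $J$ has the $2$-jet of the identity there. For $n\geq3$ a conformal map of a connected manifold is determined by its $2$-jet at one point \cite{Ko}. Hence $J=\Id$ and $b=1$.
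\end{proof}

\section{Recovery of nonlinear equations}\label{sec_nonlinear}

The observation behind this section is that the Poisson embedding of the linearized equation is the pullback of the contact form under the map $(x,f)\mapsto j^1u_f(x)$.

\begin{proof}[Proof of Theorem \ref{thm_main}]
(a) Fix a ball $W_0\Subset W$. Let $\mE\subset C_c^\infty(W)$ be finite dimensional, and let $W'\Subset W$ be an open set containing $W_0$ and the supports of the elements of $\mE$. For small $f\in\mE$, the linearization of $Q_j$ at $u_f^j$ is admissible. By elliptic regularity and the implicit function theorem, $u_f^j(x)$ is smooth in $(x,f)$.

\emph{Step 1: a family of diffeomorphisms.} Let $\dot u_{f,\phi}^j$ be the derivative of $u_f^j$ in the direction $\phi\in C_c^\infty(W')$. It solves the linearized equation with source $\phi$. Differentiating $S_1=S_2$ gives $\dot u_{f,\phi}^1=\dot u_{f,\phi}^2$ in $W$. By Theorem \ref{thm_lin} there are diffeomorphisms $J_f:M_1\to M_2$ and positive functions $b_f$ with
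\begin{equation}\label{family}
\dot u_{f,\phi}^1(x)=b_f(x)\,\dot u_{f,\phi}^2(J_f(x)).
\end{equation}
By \eqref{separate}, this relation for $\phi\in C_c^\infty(W_0)$ determines $J_f$. In particular $J_f$ does not depend on $W'$, and $J_f=\Id$ on all of $W$. Put $J=J_0$.

The Poisson embeddings of the linearized operators are continuous in $(x,f)$ up to the boundary. So \eqref{separate} and the compactness of $M_2$ show that $J_f(x)$ is continuous in $(x,f)$. Near an interior point we then have $J_f=(V_f^2)^{-1}\circ V_f^1$, with quotient coordinates $V_f^j$ depending smoothly on $f$. Hence $\Psi(x,f)=(J_f(x),f)$ is a smooth local diffeomorphism over the interior.

\emph{Step 2: the contact transformation.} Fix $x_1\in\Mi_1$ and let $x_2=J(x_1)$. By Proposition \ref{prop_runge} we can choose $\mE$ so that
\[
\pi_j:(x,f)\mapsto j^1u_f^j(x)
\]
is a submersion near $(x_j,0)$ for $j=1,2$. The form $\theta_j=\pi_j^*\theta$ takes the value $\dot u_{f,\phi}^j(x)$ on a tangent vector $(\xi,\phi)$. Thus \eqref{family} says that
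\[
\theta_1=b_f\,\Psi^*\theta_2.
\]
Since $d\theta$ is nondegenerate on $\ker\theta$, the kernel of $d\pi_j$ is the null space of $d\theta_j|_{\ker\theta_j}$. This null space does not change when $\theta_j$ is multiplied by a nonvanishing function. Hence $\Psi$ locally maps fibers of $\pi_1$ to fibers of $\pi_2$. It descends to a contact transformation $\Phi$ near $0_{x_1}$ with
\begin{equation}\label{Phi}
\Phi(j^1u_f^1(x))=j^1u_f^2(J_f(x)).
\end{equation}
In particular $\Phi(0_x)=0_{J(x)}$, and $\Phi=\Id$ over $W$.

The germs of $\Phi$ along the zero section do not depend on $\mE$, since two choices can be compared with their sum. By paracompactness they patch to a map on a neighborhood of the zero section. This map is a local diffeomorphism and restricts to a diffeomorphism of the zero sections. It is therefore a diffeomorphism between smaller neighborhoods.

\emph{Step 3: the equation.} Taking tangent planes to the graphs in \eqref{Phi} gives
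\[
\Phi^{(2)}(j^2u_f^1(x))=j^2u_f^2(J_f(x)).
\]
By Proposition \ref{prop_runge} we can choose $\mE$ to consist of sources vanishing near $x_1$ and $x_2$, and so that $(x,f)\mapsto j^2u_f^1(x)$ is a submersion into the hypersurface $\{F_1=0\}$ near $(x_1,0)$. Then $F_2\circ\Phi^{(2)}$ vanishes on this hypersurface near $0_{x_1}$. Both $F_1$ and $F_2\circ\Phi^{(2)}$ have nonzero differential, so \eqref{contact} holds with a unique smooth nonvanishing $c$.

If $x_1\in W$, add to $\mE$ a source that is nonzero at $x_1$. The jets $j^2u_f^1(x)=j^2u_f^2(x)$ then fill a neighborhood of $0_{x_1}$, and both $F_j$ take the value $f(x)$ on them. Thus $c=1$ there.

\medskip
(b) Fix a $1$-jet near the zero section, and a small $2$-jet above it at which $F_1=0$. The contact hyperplane is the sum of the Lagrangian plane given by this $2$-jet and the vertical space $\{dx=du=0\}$. Split the image hyperplane in the same way, using the image $2$-jet. The map $d\Phi$ is conformally symplectic and preserves the first summand. In suitable dual bases it is therefore
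\[
(\xi,\eta)\mapsto(\xi+B\eta,\ \gamma\eta),
\]
with $B$ symmetric and $\gamma\neq0$. Nearby $2$-jets are the graphs $\eta=Y\xi$ with $Y$ symmetric, and $\Phi^{(2)}$ acts by $Y\mapsto\gamma Y(I+BY)^{-1}$.

Both equations are affine in the second derivatives. So for positive definite matrices $a_1,a_2$ and small $Y$,
\[
\tr(a_1Y)=0\quad\Longrightarrow\quad\tr\big(a_2Y(I+BY)^{-1}\big)=0.
\]
The linear terms show that $a_1$ and $a_2$ are proportional. We may assume that both equal $I$ and that $B=\operatorname{diag}(\beta_1,\dots,\beta_n)$. The quadratic terms give $\tr(BY^2)=0$ whenever $\tr Y=0$. Thus $\beta_k+\beta_l=0$ for all $k\neq l$, and for $n\geq3$ this forces $B=0$.

Hence $\Phi$ preserves the vertical spaces. Near the zero section it therefore covers a diffeomorphism in the variables $(x,u)$. Being a contact transformation, it is the map induced by this diffeomorphism.

\medskip
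(c) Let $f$ be small and supported in a fixed compact subset of $W$. The map $\Phi\circ j^1u_f^1$ is $C^{1,\alpha}$ close to $x\mapsto0_{J(x)}$, and it pulls $\theta$ back to zero. Its base component is thus a diffeomorphism $M_1\to M_2$, equal to the identity on $W$. Its image is the graph of $j^1v$ for a function $v$ that is small in $C^{2,\alpha}$ and vanishes on $\p M_2$. In $W$ we have $v=u_f^1$. By \eqref{contact}, $Q_2(v)=0$ outside $\operatorname{supp}f$, and $Q_2(v)=f$ on $\operatorname{supp}f$, where $c=1$ on small jets. By uniqueness $v=u_f^2$, so $S_1(f)=S_2(f)$.
\end{proof}

The same argument applies to boundary measurements.

\begin{Theorem}\label{thm_nlbdry}
Let $Q_j$ be admissible, and let $\Gamma$ and $\nu_j$ be as in Theorem \ref{thm_bdry}. Suppose that for all $f\in C_c^\infty(\Gamma)$ small in $C^{2,\alpha}$, the small solutions of $Q_j(u^j)=0$, $u^j|_{\p M_j}=f$ satisfy $\nu_1u^1=\nu_2u^2$ on $\Gamma$. Then the conclusions of Theorem \ref{thm_main}(a) and (b) hold over $\Mi_j\cup\Gamma$, with the conditions over $W$ replaced by $\Phi=\Id$ over $\Gamma$. Here the $1$-jets over $\Gamma$ are identified by setting $\nu_1=\nu_2$.
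\end{Theorem}
\begin{proof}
Take $\mE\subset C_c^\infty(\Gamma)$. Theorem \ref{thm_bdry} gives \eqref{family}, with $J_f=\Id$ on $\Gamma$. The proof above used two further facts about the linearized equations: that jets can be prescribed, and that points can be separated. Both follow from Proposition \ref{prop_runge} on a manifold enlarged by a thin cap over $\Gamma$, since solutions with sources in the cap restrict to solutions with boundary values in $C_c^\infty(\Gamma)$. For the continuity of $J_f$, attach the cap away from the points being compared. To obtain jets and quotient coordinates at a point of $\Gamma$, attach it around that point.

Steps 1--3 and the proof of (b) now apply at every point of $\Mi_1\cup\Gamma$. At points of $\Gamma$ the maps $\pi_j$ are still locally projections, since they are submersive in $f$ for fixed $x$. Finally \eqref{Phi} gives $\Phi=\Id$ over $\Gamma$.
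\end{proof}

\appendix

\section{Runge approximation}\label{sec_runge}

We use the usual duality with unique continuation; compare \cite[Appendix A]{LLS} and \cite[Section 2]{OA1}.

\begin{proof}[Proof of Proposition \ref{prop_runge}]
By solving the Cauchy problem in formal power series and using Borel's lemma, we find $v\in C^\infty(M)$ with the prescribed jets, such that $v|_{\p M}=0$ and $Lv$ is flat on $Z\cup\p M$. Let $\ell$ be a linear functional of finite jets on $Z$ that annihilates $u_f$ for all $f\in C_c^\infty(W\setminus Z)$. By finite dimensional duality it is enough to show that $\ell(v)=0$.

The functional $\phi\mapsto\ell(G\phi)$ is continuous on $C^\infty(M)$. On $\Mi\setminus Z$ it is a distributional solution of the adjoint equation, since $\ell(GL\phi)=\ell(\phi)=0$ for test functions there. It vanishes on $W\setminus Z$, and hence on the connected set $\Mi\setminus Z$. Every function that is flat on $Z\cup\p M$ is a $C^\infty$ limit of functions in $C_c^\infty(\Mi\setminus Z)$. Thus $\ell(v)=\ell(GLv)=0$.
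\end{proof}

\end{document}
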